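\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Leb}{\mathrm{Leb}}

\title{Convex projective orbifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
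A convex projective orbifold is a quotient $\Om/\G$, with $\Om\subset\mathbb P^n(\R)$ open and properly convex and $\G$ discrete. We characterise finiteness of its volume in terms of the holonomy, in every dimension and with no assumption on $\partial\Om$, on the irreducibility of $\G$ or on the ends. The volume is finite if and only if $\G$ has non-zero homology in degree $n$ relative to the complex of its cuspidal subgroups. For manifolds, this happens if and only if the injectivity radius tends to zero at infinity. The volume outside a ball of radius $R$ is then $O(e^{-R/2})$, and this bound is optimal in every dimension.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Examples of quasi-divisible convex sets}

An open subset $\Om$ of $\mathbb P^n(\R)$, $n\ge2$, is \emph{properly convex} if it is the image of an open convex cone $C\subset V=\R^{n+1}$ whose closure contains no line. It carries the Hilbert distance $d$, the logarithm of a cross-ratio, and the Busemann measure $\mu$. As in \cite{Mar12}, we put no factor $\frac12$ in $d$, so that on an ellipsoid $d$ is twice the hyperbolic distance. Throughout, $\G$ is a discrete subgroup of $\SL(V)$ preserving $C$, and $M=\Om/\G$. Every discrete group of automorphisms of $\Om$ has a subgroup of index at most two of this kind. One says that $\G$ \emph{quasi-divides} $\Om$ if $\mu(M)<\infty$.

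Hyperbolic lattices quasi-divide the ellipsoid. The group $\SL_k(\Z)$ quasi-divides the projectivised cone of positive definite quadratic forms, and for $k\ge3$ the end of the quotient is not a cusp. Non-homogeneous examples exist in every dimension; see for instance \cite{BM}.

The following example shows that one cannot look at parabolic elements alone. Let $\G_0\subset \mathrm{SO}_{2,1}(\R)$ uniformise the thrice-punctured sphere, and let $\phi:\G_0\to\R$ be a homomorphism which is irrational on the three peripheral generators. The matrices $\mathrm{diag}(e^t\g,e^{-3t})$, with $\g\in\G_0$ and $t\in\phi(\g)+\Z$, form a group which quasi-divides the cone over a disc in $\mathbb P^3(\R)$. The quotient is not compact, yet no element is parabolic.

Let us recall which criteria are known. Marquis proved in \cite{Mar12} that a convex projective surface with non-abelian fundamental group has finite volume if and only if it is of finite type and its ends have parabolic holonomy. For strictly convex $\Om$, the theory is due to Cooper, Long and Tillmann \cite{CLT} and, when $\partial\Om$ is also $C^1$, to Crampon and Marquis \cite{CM14}. In that case the volume is finite exactly when the thick part is compact, and the ends are then hyperbolic cusps \cite[Theorems 0.4, 0.5 and 0.8]{CLT}. Without strict convexity, Ballas, Cooper and Leitner determined which generalized cusps have finite volume \cite[Theorem 0.6]{BCL}. Fl\'echelles and Hwang \cite{FH}, after Marquis \cite{Mar17}, settled the case of reflection groups acting on their Vinberg domain.

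\subsection{Statement of the main results}

For $g\in\GL(V)$, let $\ell(g)$ be the maximum of $\bigl|\log|\lambda|\bigr|$ over the eigenvalues $\lambda$ of $g$. On $\G$, this is the translation length up to a factor between $1$ and $2$.

\begin{defi}
A subgroup $P$ of $\G$ is \emph{cuspidal} if it is nilpotent and $\{\g\in P:\ell(\g)\le1\}$ is infinite. We write $\T$ for the simplicial complex whose simplices are the finite chains of cuspidal subgroups. The group $\G$ acts on it by conjugation, and $H_*(\G,\T)$ denotes the relative rational homology of the map $E\G\times_\G\T\to B\G$.
\end{defi}

These objects depend only on the group $\G$ and the function $\ell$, and not on $\Om$. For surfaces, the cuspidal subgroups are the cyclic parabolic subgroups.

\begin{theo}[Theorem \ref{main}]\label{A}
The following are equivalent:
\begin{itemize}
\item $M$ has finite volume;
\item $H_n(\G,\T)\neq0$;
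\item the volume of the ball $B_M(x,1)$ tends to $0$ as $x$ leaves every compact subset of $M$.
\end{itemize}
For a manifold, the last condition says that the injectivity radius tends to $0$ at infinity.
\end{theo}

\begin{theo}[Theorem \ref{main} and Proposition \ref{sharp}]\label{B}
If $M$ has finite volume and $o\in M$, there is a constant $A$ such that
\[
\mu\bigl(M\smallsetminus B_M(o,R)\bigr)\le A\,e^{-R/2}\qquad\text{for all }R\ge0 .
\]
For every $n\ge2$ there are manifolds for which the reverse inequality holds, with another positive constant.
\end{theo}

We do not assume that $\G$ is finitely generated, torsion-free or irreducible. For manifolds, the criterion can be put in the form ``finite type and parabolic ends''.

\begin{theo}[Theorem \ref{boundary}]\label{C}
Suppose that $\G$ is torsion-free. Then $M$ has finite volume if and only if it is the interior of a compact manifold $\overline M$ and there is an equivariant map from the boundary of the universal cover of $\overline M$ to $\T$ which is a homotopy equivalence.
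\end{theo}

\begin{theo}[Corollary \ref{low}]\label{D}
Suppose that $n\in\{2,3\}$ and that $\G$ is torsion-free and not virtually abelian. Then $M$ has finite volume if and only if it is the interior of a compact manifold whose boundary components are $(n-1)$-tori with cuspidal holonomy groups.
\end{theo}

For $n=2$ this is the theorem of Marquis. We do not consider his variant for surfaces with geodesic boundary.

The text is arranged as follows. The first part expresses the Hilbert geometry through the order defined by $C$. The second part studies nilpotent groups: we minimise their displacement by averaging, and we attach nilpotent matrices to cuspidal groups. The third part shows that the locus where the short elements generate a cuspidal group has the homotopy type of $\T$. The fourth part proves Theorems \ref{A} and \ref{B}. We show that this locus is a neighbourhood of infinity, sweep it out by heat operators and estimate the volume swept. The fifth part deduces Theorems \ref{C} and \ref{D}.

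Several ideas come from elsewhere. The complex $\T$ plays the part of the rational Tits building in Borel and Serre \cite{BS}. In non-positive curvature, Avramidi and Nguyen Phan \cite{AN} use chains of nilpotent groups and their centres to push the thin part to infinity. Homology relative to parabolic subgroups was used for Kleinian groups by Kapovich \cite{Kap}. Lengthening short loops and Morse theory for displacement functions go back to Kazhdan, Margulis and Gromov; see \cite{Rag,BGS,Gel}. The Margulis lemma in Hilbert geometry is due to \cite{CM13,CLT}, and the splitting argument in Lemma \ref{closed} is in the spirit of Vey \cite{Vey}.

\section{Hilbert geometry}

\subsection{The norms attached to a cone}

We use the same letter for a point of $C$ and its image in $\Om$. Write $v\le w$ if $w-v\in\overline C$. Each $x\in C$ defines a norm
\[
|v|_x=\min\{t\ge0:\ -tx\le v\le tx\}
\]
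on $V$. Let $B_x$ be its unit ball and $\|\cdot\|_x$ the operator norm, which depends only on the image of $x$ in $\Om$. We have
\begin{equation}\label{dist}
d(x,y)=\log\bigl(|x|_y\,|y|_x\bigr),\qquad \|g\|_y\le e^{d(x,y)}\|g\|_x .
\end{equation}
For $g\in\GL(V)$, let $\rho(g)$ be the spectral radius, and let $\theta(g)$ be the largest modulus of the principal logarithm of an eigenvalue. Put
\[
\delta_x(g)=\max\bigl(\log\|g\|_x,\ \log\|g^{-1}\|_x\bigr),\qquad
\sigma_x(g)=\max\bigl(\delta_x(g),\theta(g)\bigr).
\]
Thus $\ell\le\delta_x$ and $\ell\le\theta$. If $gC=C$, then $\|g\|_x=|gx|_x$. In particular $\delta_x(\g)\le d(x,\g x)\le2\delta_x(\g)$ for $\g\in\G$. Moreover, $\|g\|_x\le\lambda$ means $\lambda x-gx\in\overline C$, and $\|g\|_x<\lambda$ means $\lambda x-gx\in C$. This gives the following convexity property.

\begin{fact}\label{conv}
Suppose that $gC=C$ and $\|g\|_x\le\lambda$. If $\|g\|_y\le\lambda$ then $\|g\|_{x+y}\le\lambda$, and if $\|g\|_y<\lambda$ then $\|g\|_{x+y}<\lambda$. The same holds with $\delta(g)$ in place of $\|g\|$.
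\end{fact}

\subsection{Short elements}

\begin{lemm}\label{small}
For every $\eps>0$ there is $\eta>0$, depending only on $\eps$ and $n$, such that for all $x\in C$ and $g\in\GL(V)$,
\[
\sigma_x(g)<\eta\ \Rightarrow\ \|g-1\|_x<\eps,\qquad\qquad
\|g-1\|_x<\eta\ \Rightarrow\ \sigma_x(g)<\eps .
\]
\end{lemm}

\begin{proof}
The second implication is clear. The norms on $V$ form a compact family up to linear isomorphism. A sequence of counterexamples to the first implication would therefore yield a non-trivial unipotent isometry of a norm, and there is none.
\end{proof}

Put $S_\eta(x)=\{\g\in\G:\sigma_x(\g)<\eta\}$. This set is finite and symmetric, and takes finitely many values when $x$ stays in a compact set and $\eta\le1$. By the Zassenhaus lemma \cite[Theorem 8.16]{Rag}, the identity has a neighbourhood in $\SL(V)$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Lemma \ref{small} and the compactness of the family of norms give the next fact.

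\begin{fact}\label{zass}
There is $\eta_0\in(0,1)$ such that every $S_{\eta_0}(x)$ lies in a connected nilpotent Lie subgroup of $\SL(V)$.
\end{fact}

From now on, $0<\eta<\eta_0$.

\subsection{Some estimates of volume}

We write $a\lesssim b$ if $a\le cb$ for a constant $c$, and $a\asymp b$ if $a\lesssim b\lesssim a$. This applies to numbers and to vectors of $\overline C$.

By Benz\'ecri's theorem \cite{Ben}, the pointed properly convex open sets form a compact family up to projective equivalence. So the balls of a given radius in $\Om$ have measure $\asymp1$. For the same reason, if $z\in C$ and $E\subset C$ is a compact set with $x\asymp z$ for all $x\in E$, then the image of $E$ in $\Om$ has measure
\begin{equation}\label{leb}
\lesssim\ \Leb\bigl([1,2]\cdot E\bigr)\big/\Leb(B_z).
\end{equation}

\begin{lemm}\label{count}
For fixed $\eta$ and $r>0$, and uniformly in $x$,
\[
\#S_\eta(x)\ \asymp\ \#\{\g\in\G:d(x,\g x)\le r\}\ \asymp\ \mu(B_M(x,1))^{-1}.
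\]
If $M$ is a manifold, these quantities are large exactly when the injectivity radius at $x$ is small.
\end{lemm}

\begin{proof}
Let $N_r$ be the middle term. The matrices with $\delta_x\le r$ can be divided into boundedly many classes, so that $\|g^{-1}g'-1\|_x<\eps$ whenever $g$ and $g'$ are in the same class. With Lemma \ref{small}, this gives the first comparison. Almost every point of $B_M(x,1)$ has at most $N_2$ preimages in $B_\Om(x,1)$, and at least $N_1$ in $B_\Om(x,2)$. This gives the second. Finally, if $N_1$ is large, the first comparison provides a non-trivial element with small displacement. Conversely, the powers of such an element make $N_1$ large when $\G$ is torsion-free.
\end{proof}

The next lemma is classical in tame geometry; see \cite{YC}.

\begin{lemm}\label{poly}
Let $f:[0,1]^p\to V$ be a polynomial map, $p\ge n+1$, such that the minors of order $n+1$ of its differential are bounded by $J$. Then $\Leb(f([0,1]^p))\le cJ$, where $c$ depends only on $n$, $p$ and the degree of $f$.
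\end{lemm}

\begin{proof}
By semi-algebraic choice, with the coefficients of $f$ as parameters, there is a semi-algebraic subset of $[0,1]^p$ of bounded complexity which $f$ maps bijectively onto $f([0,1]^p)$. Its dimension is at most $n+1$, and its $(n+1)$-dimensional measure is bounded by the Cauchy--Crofton formula. The area formula concludes the proof.
\end{proof}

\section{Dynamics of nilpotent groups}

\subsection{Eigenvalues}

Discrete nilpotent subgroups of $\GL(V)$ are finitely generated \cite[Chapter III]{Rag}. If $S$ is a finite symmetric set, $|g|_S$ denotes the word length in $\langle S\rangle$.

\begin{lemm}\label{nil}
Let $P=\langle S\rangle$ be a nilpotent subgroup of $\GL(V)$.
\begin{enumerate}
\item On $P$, the function $\rho$ is submultiplicative, and $\|g\|\lesssim\rho(g)(1+|g|_S)^n$.
\item If $P\subset\G$ is cuspidal, then so are its subgroups of finite index and its centre, and $\{\g\in P:\theta(\g)<\eta\}$ is infinite for every $\eta$.
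\end{enumerate}
\end{lemm}

\begin{proof}
The identity component of the complex Zariski closure of $P$ is the product of a torus and a unipotent group. Conjugation by an element of $P$ induces on the torus an automorphism which is unipotent and of finite order, hence trivial. So $P$ preserves the weight spaces of the torus, and a subgroup $P_1$ of finite index acts on each of them by a character times a unipotent representation. Consequently the eigenvalues of $g\in P$ on the $j$-th weight space have a common modulus $\chi_j(g)$, and $\chi_j$ is a character. We have $\rho=\max\chi_j$ and $\ell=\max|\log\chi_j|$. In a unipotent group the norm grows at most like the $n$-th power of the word length, so (1) follows.

Suppose that $P$ is cuspidal. As $\ell$ is subadditive, its subgroups of finite index are cuspidal. Thus the characters of $P_1$ send infinitely many elements into a compact set, and suitable quotients of these give infinitely many elements with $\theta<\eta$. If $[P,P]$ is finite, the centre has finite index. Otherwise $[P,P]$ meets the centre in an infinite group, on which $\ell$ vanishes.
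\end{proof}

\subsection{Averaging}

\begin{lemm}\label{aver}
Let $S$ be a finite symmetric set of linear automorphisms of $C$ which generates a nilpotent group. If $m$ is large enough, then for all $s\ge1$ the series
\[
T_{S,s}=\sum_{g\in\langle S\rangle}\rho(g)^{-1}\bigl(1+|g|_S/s\bigr)^{-m}\,g
\]
converges and maps $C$ into $C$. For $y\in T_{S,s}C$ and $\g\in\langle S\rangle$ we have $\log\|\g\|_y\le\log\rho(\g)+m|\g|_S/s$. In particular $y$ lies in the convex cone
\[
Y(S,s)=\{y\in C:\ \delta_y(\g)\le\ell(\g)+m|\g|_S/s\ \text{ for all }\g\in\langle S\rangle\}.
\]
\end{lemm}

\begin{proof}
Convergence follows from Lemma \ref{nil} and the polynomial growth of nilpotent groups. For $x\in C$ we have $T_{S,s}x\ge x$, so $T_{S,s}x\in C$. If $a(g)$ is the coefficient of $g$, then $a(\g^{-1}g)\le\rho(\g)(1+|\g|_S/s)^ma(g)$. Summing gives $\g y\le\rho(\g)(1+|\g|_S/s)^m\,y$.
\end{proof}

\subsection{Cusp directions}

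A cuspidal group need not contain a non-trivial unipotent element, but it stays close to a unipotent one-parameter group.

\begin{defi}
Let $Z$ be an abelian subgroup of $\G$, and let $\R[Z]$ be the algebra it spans in $\mathrm{End}(V)$. We write $\n(Z)$ for the vector space of nilpotent $X\in\R[Z]$ such that $\exp(\R X)$ has relatively compact image in $\R[Z]^\times/Z$.
\end{defi}

If $Z\subset Z'$, then $\n(Z)\subset\n(Z')$.

\begin{lemm}\label{dir}
If $Z$ is abelian and cuspidal, then $\n(Z)\ne0$.
\end{lemm}

\begin{proof}
The group $L=\{X\in\R[Z]:e^X\in Z\}$ is discrete, hence a lattice in its span. So the nilpotent elements of this span belong to $\n(Z)$. By Lemma \ref{nil}, taking principal logarithms gives infinitely many elements of $L$ with $\rho<1$. The seminorm $\rho$ is therefore not a norm on the span of $L$.
\end{proof}

\begin{lemm}\label{approx}
Let $Z\subset\G$ be abelian, let $\n$ be a subspace of $\n(Z)$, and let $Y_1,Y_2,\dots$ be subsets of $C$. Suppose that
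\begin{itemize}
\item for each $\g\in Z$, the function $y\mapsto\delta_y(\g)$ is bounded on $\bigcup_sY_s$;
\item for each $X\in\n$, $\sup_{y\in Y_s}\|X\|_y\to0$ as $s\to\infty$.
\end{itemize}
Given $\eps>0$, the following holds for $s$ large. For every $X\in\n$ one can write $e^X=\g h$, with $\g\in Z$ and $\|h-1\|_y<\eps$ for all $y\in Y_s$.

The two hypotheses hold if $Y_s=Y(S,s)$, with $\langle S\rangle$ nilpotent and containing $Z$.
\end{lemm}

\begin{proof}
Finitely many elements of $Z$ span $\R[Z]$. So the first hypothesis bounds all the norms $\|\cdot\|_y$ on $\R[Z]$ by a single norm. Let $\mathcal V$ be a small open neighbourhood of $1$ in $\R[Z]^\times$. The closure of the image of $\exp\n$ in $\R[Z]^\times/Z$ is compact, so $\exp\n\subset Z\,\mathcal V\exp F$ for a finite set $F\subset\n$. By the second hypothesis, the elements of $\exp F$ are close to $1$ for $\|\cdot\|_y$ when $y\in Y_s$ and $s$ is large. This proves the first assertion.

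For $Y_s=Y(S,s)$ the first hypothesis is clear. Let $X\in\n$ and $u\in\R$, and write $e^{uX}=\g h$ with $h$ in a fixed compact subset of $\R[Z]^\times$. Then $\ell(\g)=\ell(h)$, so $\limsup_s\sup_{Y_s}\|e^{uX}\|_y$ is bounded independently of $u$. Now $uX$ is a linear combination of $1,e^{uX},\dots,e^{nuX}$ with universal coefficients. Letting $u\to\infty$ gives the second hypothesis.
\end{proof}

\section{The cuspidal part}

\subsection{Homotopy type}

\begin{defi}
The \emph{cuspidal part} $\Om^\eta$ is the set of $x\in\Om$ such that $\langle S_\eta(x)\rangle$ is cuspidal. We put $M^\eta=\Om^\eta/\G$ and $K_\eta=M\smallsetminus M^\eta$.
\end{defi}

The set $\Om^\eta$ is open and invariant, and shrinks as $\eta$ decreases. Since the action is proper, any compact subset of $M$ lies in $K_\eta$ for $\eta$ small. For a finite set $S\subset\G$, put $U^\eta_S=\{x:S\subset S_\eta(x)\}$. By Fact \ref{conv}, this set is open and convex.

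\begin{prop}\label{type}
The spaces $\Om^\eta$ and $\T$ admit equivariant weak homotopy equivalences to a common $\G$-space. For $\eta'<\eta$, the inclusion $\Om^{\eta'}\subset\Om^\eta$ is a homotopy equivalence. In particular $H_*(\G,\T)\simeq H_*(M,M^\eta;\Q)$.
\end{prop}

\begin{proof}
Give each poset the topology whose open sets are the upper sets. We use two theorems of McCord \cite{McC}. First, the order complex of a poset maps naturally to the poset by a weak equivalence. Second, a continuous map to a poset is a weak equivalence if the preimage of each principal upper set is contractible.

Let $\mathcal P$ be the poset of cuspidal subgroups. Let $\mathcal S$ be the poset of finite symmetric subsets of $\{\g\in\G:\theta(\g)<\eta\}$ which generate a cuspidal group. Under the map $S_\eta:\Om^\eta\to\mathcal S$, the preimage of $\{S':S'\supset S\}$ is $U_S^\eta$. It is open and convex, and it is non-empty by Lemma \ref{aver}, since $\ell\le\theta<\eta$ on $S$. So $S_\eta$ is a weak equivalence.

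For $P\in\mathcal P$, the poset $\{S\in\mathcal S:S\subset P\}$ is non-empty. Indeed, by Lemma \ref{nil}, the elements of $P$ with $\theta<\eta$ generate a cuspidal group, and this group is finitely generated. The poset is closed under unions, hence contractible. By Quillen's fibre lemma \cite[Proposition 1.6]{Qui}, the map $S\mapsto\langle S\rangle$ is a weak equivalence $\mathcal S\to\mathcal P$. So $x\mapsto\langle S_\eta(x)\rangle$ is an equivariant weak equivalence $\Om^\eta\to\mathcal P$.

On $\Om^{\eta'}$ the maps for $\eta'$ and $\eta$ are pointwise comparable, hence homotopic. This gives the second assertion. The third follows because $\Om$ is contractible and $\G$ acts on it properly.
\end{proof}

\subsection{Homology in top degree}

\begin{prop}\label{top}
We have $H_n(\G,\T)\ne0$ if and only if $K_\eta$ is compact for every $\eta$.
\end{prop}

\begin{proof}
The orbifold $M$ is an oriented rational homology manifold. By Poincar\'e duality, $H_n(M,M^\eta;\Q)$ is the space of locally constant functions $K_\eta\to\Q$ with compact support. If all the $K_\eta$ are compact, we conclude by choosing a non-empty one.

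Conversely, by Proposition \ref{type}, restriction from $K_{\eta'}$ to $K_\eta$ is an isomorphism between these spaces of functions. A non-zero class thus gives a compatible family of functions. They glue to a locally constant function on $M$, which must be a non-zero constant. Its restriction to $K_\eta$ has compact support, so $K_\eta$ is compact.
\end{proof}

\section{Convex projective orbifolds of finite volume}

\subsection{Near infinity, the short elements generate a cuspidal group}

\begin{prop}\label{collapse}
Suppose that $\mu(B_M(x,1))\to0$ at infinity. Then $K_\eta$ is compact for every $\eta$.
\end{prop}

We keep this hypothesis throughout the subsection, and we fix $\eta$. Put
\[
W_S=\{x\in\Om:S_\eta(x)=S\}.
\]
By Lemma \ref{count}, the image of $W_S$ in $M$ is relatively compact.

Write $C=C_1+\dots+C_k$, with $V=\bigoplus V_i$ and $C_i\subset V_i$ irreducible. This decomposition is unique, so $\G$ permutes the $V_i$. An element which permutes them non-trivially has two eigenvalues whose arguments differ by at least $2\pi/3$. Hence the elements with $\theta<\eta$ preserve every $V_i$. Let $S_0$ be the set of $\g\in\G$ with $\ell(\g)<\eta$ which act on each $V_i$ by a positive scalar. It is contained in every $S_\eta(x)$.

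\begin{lemm}\label{closed}
If $W_S$ is non-empty and closed in $\Om$, then $S=S_0$.
\end{lemm}

\begin{proof}
Let $\G'$ be the group of elements of $\G$ which centralise $S$ and preserve each $V_i$. It has finite index in the stabiliser of $W_S$. The translates of $W_S$ form a locally finite family, so $W_S/\G'$ is compact.

\emph{Step 1.} Let $x\in W_S$, and put $S'=\{\g\in\G:\theta(\g)<\eta,\ \delta_x(\g)\le\eta\}$. This set generates a nilpotent group. Lemma \ref{aver}, applied in each $C_i$, gives a point $y=\sum y_i$ of $C$ such that $\|\g|_{V_i}\|_{y_i}$ is as close as we wish to $\rho(\g|_{V_i})$, for all $i$ and all $\g\in S'$. In particular we may assume $\delta_y<\eta$ on $S'$.

For small $t>0$, the point $x-ty$ is interior to $W_S$. Indeed, let $\g\in S'\smallsetminus S$. Then $\delta_x(\g)=\eta$, and Fact \ref{conv} applied to $x=(x-ty)+ty$ shows that $\delta_{x-ty}(\g)>\eta$. For the other elements with $\theta<\eta$, the relevant inequality is already strict at $x$. It follows that $W_S/\G'$ has finite positive volume.

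\emph{Step 2.} Fix $\g\in S$ and $i$, and put $\rho_i=\rho(\g|_{V_i})$. The function $f(x)=\|\g|_{V_i}\|_{x_i}$ is continuous and $\G'$-invariant, so it has a maximum on $W_S$, at a point $x$. Suppose that $f(x)>\rho_i$. In Step 1 we can then take $f(y)<f(x)$, and Fact \ref{conv} gives $f(x-ty)>f(x)$, a contradiction. Hence
\[
\g x_i\le\rho_i\,x_i\qquad\text{for all }x\in W_S .
\]
So the powers of $\rho_i^{-1}\g|_{V_i}$ are bounded, and their Ces\`aro means converge to the spectral projection $\pi$ onto $\ker(\g|_{V_i}-\rho_i)$. By the Perron--Frobenius theorem, $\pi\neq0$. Extend $\pi$ by zero on the other $V_j$. Then $\pi\overline C\subset\overline C$, and $\pi x\le x$ for all $x\in W_S$.

The projection $\pi$ commutes with $\G'$. It also commutes with any $\g'$ which lies in a set $S_\eta(x')$ containing $\g$. Indeed, $\g'$ preserves the $V_j$, and an element of a connected nilpotent linear group preserves the generalised eigenspaces of any other element.

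\emph{Step 3.} Let $x\in W_S$, and put $x_t=e^{-t\pi}x=x-(1-e^{-t})\pi x$ for $t\ge0$. We have $x_t\ge e^{-t}x$, so $x_t\in C$. We claim that $x_t\in W_S$ for all $t\ge0$. The set of such $t$ is closed. Suppose that it contains $t$, and let $\tau>0$ be small, so that $S\subset S_\eta(x_{t+\tau})$. If $\g'\in S_\eta(x_{t+\tau})$, then $e^{\tau\pi}$ commutes with $\g'$ and maps $C$ into $C$. Therefore $\delta_{x_t}(\g')\le\delta_{x_{t+\tau}}(\g')$, and $\g'\in S$. This proves the claim.

\emph{Step 4.} The map $g=e^\pi$ thus commutes with $\G'$, and satisfies $g\Om\subset\Om$ and $g^{-1}W_S\subset W_S$. Let $E$ be a Borel fundamental domain for $\G'$ in $W_S$. The set $g^{-1}E$ injects into $W_S/\G'$, so
\[
\mu_{g\Om}(E)=\mu_\Om(g^{-1}E)\le\mu_\Om(E).
\]
If $g\Om\ne\Om$, the Finsler unit balls of $g\Om$ are strictly smaller than those of $\Om$ at every point \cite[\S1.4]{Mar12}. This contradicts the last inequality, since $0<\mu_\Om(E)<\infty$. So $gC=C$, and $1-\pi=\lim g^{-j}$ maps $\overline C$ into itself. Hence $C_i$ splits along the image and the kernel of $\pi$. As $C_i$ is irreducible, $\pi$ is the identity on $V_i$, and $\g|_{V_i}=\rho_i$.
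\end{proof}

\begin{proof}[Proof of Proposition \ref{collapse}]
Let $\mathcal F$ be the set of conjugacy classes of sets $S$ such that $W_S\ne\varnothing$ and $\langle S\rangle$ is not cuspidal. It is enough to show that $\mathcal F$ is finite.

Consider a class with representative $S\ne S_0$. By Lemma \ref{closed}, there is a point $x\in\Om$ which is in the closure of $W_S$ but not in $W_S$. Then $S'=S_\eta(x)$ is strictly contained in $S$, and its class is in $\mathcal F$. Choose one such class and call it the parent of the class of $S$. This makes $\mathcal F$ into a tree rooted at $S_0$. Each vertex $S'$ has finitely many children, because all of them occur within distance $1$ of the image of $W_{S'}$ in $M$, which is relatively compact.

If $\mathcal F$ is infinite, K\"onig's lemma gives an infinite branch. After conjugation we obtain sets $S_1\subsetneq S_2\subsetneq\cdots$ whose classes are in $\mathcal F$. By Fact \ref{zass}, the groups $\langle S_j\rangle$ are nilpotent of bounded class. Their union is nilpotent and discrete, hence finitely generated, hence equal to some $\langle S_j\rangle$. This group contains infinitely many elements with $\ell<\eta$. It is cuspidal, a contradiction.
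\end{proof}

\subsection{Estimate of the volume of the ends}

Fix $o\in C$, and write $|\cdot|=|\cdot|_o$.

\begin{prop}\label{decay}
If $K_\eta$ is compact for every $\eta$, then $\mu(M\smallsetminus B_M(o,R))\lesssim e^{-R/2}$ for $R\geq 0$.
\end{prop}

We shall cover the ends by finitely many sets of the following kind. They replace the triangles with one ideal vertex of \cite{Mar12}.

\begin{defi}\label{spike}
Let $Z\subset\G$ be abelian, let $X_1,\dots,X_q\in\n(Z)$ be non-zero and pairwise non-proportional, and let $Q\subset C$ be compact and non-empty. Write $u\cdot X=\sum u_iX_i$. Suppose that for every $u\in\R^q$,
\[
e^{u\cdot X}=\g_uh_u,\qquad\text{with }\g_u\in Z\ \text{ and }\ \|h_u-1\|_y\le\tfrac12\ \text{ for all }y\in Q .
\]
Put $G_t=\exp(\sum t_iX_i^2)$. The \emph{spike} defined by these data is $\{G_ty:t\in[0,\infty)^q,\ y\in Q\}$.
\end{defi}

The operator $G_t$ is the mean of $e^{u\cdot X}$ when the $u_i$ are independent centred Gaussian variables of variances $2t_i$. So the spike lies in $C$.

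\begin{lemm}\label{spikevol}
Let $E$ be the image of a spike in $M$. Then $\mu(E\smallsetminus B_M(o,R))\lesssim e^{-R/2}$. Moreover, the image of $G_ty$ leaves every compact subset of $M$ as $\max t_i\to\infty$, uniformly in $y\in Q$.
\end{lemm}

\begin{proof}
For $r=(r_1,\dots,r_q)$ with $r_i\in\{1,2,4,\dots\}$, put
\[
E_r=\{G_ty:\ r_i^2\le1+t_i\le4r_i^2,\ y\in Q\}.
\]
By symmetry we may assume $r_1\ge\dots\ge r_q$. If $q=1$, we put $r_2=1$. Fix $y_0\in Q$, and put $z=G_{(r_1^2,\dots,r_q^2)}\,y_0$. All constants below are independent of $r$.

\emph{Step 1: the set $E_r$ stays near $z$.} For $v\in V$ and $y\in Q$ we have $\pm h_uv\lesssim|v|\,h_uy$. Applying $\g_u$ gives
\begin{equation}\label{dom}
\pm e^{u\cdot X}v\ \lesssim\ |v|\,e^{u\cdot X}y .
\end{equation}
Let $\xi$ be a linear form which is non-negative on $C$. Then $p(u)=\xi(e^{u\cdot X}y_0)$ is a non-negative polynomial of degree at most $n$. Rescale $u_i$ by $r_i$ and use the equivalence of norms on polynomials of bounded degree. We find that $\xi(G_ty_0)\asymp\sup\{p(u):|u_i|\le r_i\}$ whenever $r_i^2\le t_i\le4r_i^2$, with constants independent of $\xi$. Thus $G_ty_0\asymp z$ for these $t$, and $e^{u\cdot X}y_0\lesssim z$ for $|u_i|\le r_i$.

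By \eqref{dom}, it follows that $|e^{u\cdot X}v|_z\lesssim|v|$ for $|u_i|\le r_i$. Extracting the coefficients of this polynomial in $u$, we get
\begin{equation}\label{key}
|gv|_z\lesssim|v|\quad\text{if $g$ is a polynomial in $r_1X_1,\dots,r_qX_q$ with bounded coefficients.}
\end{equation}
This has three consequences.
\begin{itemize}
\item $|o|_z\lesssim1$, so $e^{d(o,z)}\lesssim|z|$.
\item Every point $G_ty$ of $E_r$ satisfies $G_ty\asymp z$. The upper bound is \eqref{key}. For the lower bound, average \eqref{dom} with $v=G_{(1,\dots,1)}y_0$ to get $G_ty\gtrsim G_{t+(1,\dots,1)}y_0\gtrsim z$.
\item If $|u_i|\le r_i$, then $\g_u^{\pm1}z=e^{\pm u\cdot X}G_{(r_i^2)}h_u^{\mp1}y_0\lesssim z$, so $\g_uz\asymp z$.
\end{itemize}

Let $F=\{\g_u:|u_i|\le r_i\}$. If $\g_u=\g_{u'}$, then $e^{(u-u')\cdot X}$ is bounded, and so is $(u-u')\cdot X$. As the $X_i$ are pairwise independent, $\#F\gtrsim r_1r_2$. The elements of $F$ move the points of $E_r$ a bounded distance. Since the action is proper, the second assertion of the lemma follows.

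\emph{Step 2: the set $F\cdot E_r$ is thin.} Consider the polynomial map
\[
f(t,u,v)=gv,\qquad g=G_te^{u\cdot X},
\]
on the box where $0\le t_i\le4r_i^2$, $|u_i|\le r_i$, and $v$ lies in a large fixed cube of $V$. Its image contains $[1,2]\cdot F\cdot E_r$. Rescale the box to a unit cube. Up to bounded factors, each partial derivative of $f$ is of the form $gw$, where $w$ is $r_i^2X_i^2v$, or $r_iX_iv$, or a basis vector. So $|w|\lesssim r_1^2$, and $|gw|_z\lesssim1$ by \eqref{key}. Also $|gz|_z\lesssim1$ by \eqref{key}.

Hence there is a constant $c$ such that the symmetric convex body $K=c\,g^{-1}B_z$ contains $z$, and all the vectors $w$ lie in $K'=K\cap cr_1^2B_o$. The translates of $K'$ by the points of the segment $[0,z]$ spaced $3cr_1^2$ apart are disjoint and contained in $2K$. Since $\det g=1$, we obtain
\[
\Leb(K')\lesssim\min\bigl(1,\,r_1^2/|z|\bigr)\,\Leb(B_z).
\]
The maximal minors of $Df$ are determinants of vectors $w$, so they are $\lesssim\Leb(K')$. By Lemma \ref{poly} and \eqref{leb}, the image of $F\cdot E_r$ in $\Om$ has measure $\lesssim\min(1,r_1^2/|z|)$. Almost every point of the image of $E_r$ in $M$ has at least $\#F$ preimages in this set. So the image of $E_r$ in $M$ has measure
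\[
\lesssim\ \frac1{r_1r_2}\,\min\Bigl(1,\frac{r_1^2}{|z|}\Bigr).
\]

\emph{Step 3: summation.} If the image of $E_r$ is not contained in $B_M(o,R)$, then $|z|\gtrsim e^R$ by Step 1. Given $r_2$, there are at most $(1+\log_2r_2)^q$ choices for the remaining smaller $r_i$. Summing over powers of two,
\[
\mu(E\smallsetminus B_M(o,R))\lesssim\sum_{r_2}\frac{(1+\log_2r_2)^q}{r_2}\ \sum_{r_1}\min\Bigl(\frac1{r_1},\,r_1e^{-R}\Bigr)\lesssim e^{-R/2}.\qedhere
\]
\end{proof}

\begin{lemm}\label{cover}
If $K_\eta$ is compact for every $\eta$, then $M$ is the union of a compact set and of the images of finitely many spikes.
\end{lemm}

\begin{proof}
We may assume that $M$ is not compact. Choose $\eta$ such that $o\notin\Om^\eta$. Let $D\subset\Om$ be the preimage of a relatively compact open neighbourhood of $K_{\eta/4}$; it contains $o$. Closures and frontiers are taken in $\Om$. Let $\mathcal N\subset\Om^{\eta/4}$ be a closed invariant neighbourhood of $\partial D$ with compact quotient. We shall push $\partial D$ to infinity inside $\Om^\eta$, and then use a degree argument.

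\emph{Step 1: the data.} The sets $S_\tau(x)$, for $x\in\mathcal N$ and $\eta/4\le\tau\le\eta$, generate cuspidal groups and fall into finitely many conjugacy classes. Choose one exponent $m$ in Lemma \ref{aver} for all of them. For each such $S$, let $Z_S$ be the centre of $\langle S\rangle$. By Lemmas \ref{nil} and \ref{dir}, $\n(Z_S)\ne0$. The stabiliser of $S$ acts on this space through a finite group. So we can choose, equivariantly in $S$, a non-empty finite set $\mathcal X_S\subset\n(Z_S)\smallsetminus\{0\}$. For $x\in C$ over $\mathcal N$ and a large integer $s$, put
\[
y(x)=\int_{\eta/2}^{\eta}T_{S_\tau(x),s}\,x\ d\tau,\qquad\qquad
\Delta_x=\int_{\eta/4}^{\eta/2}\ \sum_{X\in\mathcal X_{S_\tau(x)}}X^2\ d\tau .
\]
These maps are equivariant. They are continuous, because the length of the set of $\tau$ with $S_\tau(x)=S$ depends continuously on $x$. By Lemma \ref{aver}, $y(x)\in Y(S_{\eta/2}(x),s)$.

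The sets $S_\tau(x)$ with $\eta/4\le\tau\le\eta/2$ form a chain, and finitely many chains occur up to conjugacy. Let $Z$ be the group generated by the corresponding $Z_S$. It is abelian, it lies in $\langle S_{\eta/2}(x)\rangle$, and it centralises $S_{\eta/4}(x)$. The matrices $X$ which appear in $\Delta_x$ belong to $\n(Z)$. Choose $\eps\le\frac12$ with $\log\frac{1+\eps}{1-\eps}<\eta/2$. Fix $s>4m/\eta$ so large that the conclusion of Lemma \ref{approx} holds for every chain, with $\n=\n(Z)$ and $Y_s=Y(S_{\eta/2}(x),s)$.

\emph{Step 2: the homotopy.} Define $\Psi_t(x)=e^{t\Delta_x}y(x)$ for $t\ge0$, and $\Psi_t(x)=-tx+(1+t)y(x)$ for $-1\le t\le0$. We claim that $\Psi_t(x)\in U^\eta_S\subset\Om^\eta$, where $S=S_{\eta/4}(x)$.

Write $y=y(x)$. For $\g\in S$ we have $\delta_y(\g)<\eta/2$, which settles the case $t\le0$. For $X\in\n(Z)$, write $e^X=\g'h$ as in Lemma \ref{approx}. Then $hy\in C$ and $d(y,hy)<\eta/2$. Since $\g'$ commutes with $\g$, \eqref{dist} gives $\delta_{e^Xy}(\g)=\delta_{hy}(\g)<\eta$. So the points $e^Xy$ lie in the convex cone over $U_S^\eta$, and so do their Gaussian means. This proves the claim.

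Take a compact subset of $C$ whose $\G$-orbit projects onto $\partial D$, and divide it according to the chain of $x$. For each of the finitely many parts, let $Q$ be the closure of its image under $y$. Let $X_1,\dots,X_q$ represent, up to proportionality, the elements of the sets $\mathcal X_S$ of the chain. These data define a spike, which contains $\Psi_t(x)$ for $t\ge0$ and $x$ in that part. Moreover $\Delta_x=\sum c_iX_i^2$, with $c_i\ge0$ and $\sum c_i$ bounded below by a positive constant. By Lemma \ref{spikevol}, the image of $\Psi_t(\partial D)$ in $M$ leaves every compact set as $t\to\infty$.

\emph{Step 3: the degree.} Interpolate linearly between $\Psi_t(x)$ and $x$, using an invariant function which equals $1$ on $\partial D$ and is supported in the interior of $\mathcal N$. This extends $\Psi_t|_{\partial D}$ to an equivariant homotopy $\overline D\to\Om$ which starts at the inclusion. It is proper on bounded time intervals, since $\overline D/\G$ is compact. So for $w\notin\Psi_t(\partial D)$, the Brouwer degree $\deg(\Psi_t,D,w)$ is defined, and it is locally constant in $(t,w)$.

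As $o\notin\Om^\eta$, the degree at $o$ is $1$ for all $t$. Suppose that a point $w\notin\overline D$ belongs to no $\Psi_t(\partial D)$. Then the degree at $w$ is $0$ for all $t$. But for large $t$ the set $\Psi_t(\partial D)$ misses the segment $[o,w]$, so the two degrees agree. This contradiction shows that the sets $\Psi_t(\partial D)$ cover $\Om\smallsetminus\overline D$. Those with $t\le0$ project into a compact subset of $M$, and the others into the images of the spikes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Combine Lemmas \ref{spikevol} and \ref{cover}.
\end{proof}

\subsection{Characterisation of finite volume}

\begin{theo}\label{main}
Let $\G\subset\SL(V)$ be a discrete group preserving $C$, and let $M=\Om/\G$. The following are equivalent:
\begin{enumerate}
\item $\mu(M)<\infty$;
\item $\mu(B_M(x,1))\to0$ at infinity;
\item $K_\eta$ is compact for every $\eta\in(0,\eta_0)$;
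\item $H_n(\G,\T)\ne0$;
\item $\mu(M\smallsetminus B_M(o,R))\le Ae^{-R/2}$ for some $A$ and all $R\ge0$.
\end{enumerate}
If $M$ is a manifold, \textup{(2)} means that the injectivity radius tends to $0$ at infinity.
\end{theo}

\begin{proof}
The implications (5)$\Rightarrow$(1)$\Rightarrow$(2) are clear. Proposition \ref{collapse} gives (2)$\Rightarrow$(3), and Proposition \ref{decay} gives (3)$\Rightarrow$(5). The equivalence of (3) and (4) is Proposition \ref{top}. The last sentence follows from Lemma \ref{count}.
\end{proof}

\begin{prop}\label{sharp}
For every $n\ge2$ there is a properly convex $n$-manifold of finite volume with $\mu(M\smallsetminus B_M(o,R))\gtrsim e^{-R/2}$.
\end{prop}

\begin{proof}
Let $C$ be the product of the Lorentz cone in $\R^3$ and $n-2$ half-lines. Let $\Sigma=\mathbb H^2/\G_0$ be an orientable cusped hyperbolic surface of finite area. The matrices of determinant one which act by positive scalars on the factors form a group $\R^{n-2}$, and we take $\G=\G_0\times\Z^{n-2}$. Then $M$ is the product of $\Sigma$ and a torus. By homogeneity, $\mu$ is a multiple of the product measure. The projection to $\Sigma$ is $1$-Lipschitz for the Hilbert distances. Finally, the part of $\Sigma$ at hyperbolic distance more than $R/2$ from a base point has area $\asymp e^{-R/2}$.
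\end{proof}

\begin{rem}
The implication (2)$\Rightarrow$(1) fails in bounded non-positive curvature, as the end $dt^2+t^{-1}d\phi^2$ shows.
\end{rem}

\section{Applications}

In this part $\G$ is torsion-free.

\subsection{The boundary at infinity}

\begin{theo}\label{boundary}
The manifold $M$ has finite volume if and only if it is homeomorphic to the interior of a compact manifold $\overline M$ and there is an equivariant map from the boundary of the universal cover of $\overline M$ to $\T$ which is a homotopy equivalence. Such a map then exists for every $\overline M$.
\end{theo}

We need a lemma.

\begin{lemm}\label{strict}
Suppose that $\mu(M)<\infty$, and fix $\eta$. Outside the preimage of a compact subset of $M$, every point $x$ admits $\g\in S_\eta(x)$ with $\delta_x(\g)>2\ell(\g)$.
\end{lemm}

\begin{proof}
By Lemma \ref{cover}, it is enough to treat a sequence $x_k$ in one spike, with $x_k\in E_r$ and $r_1\to\infty$, in the notation of Lemma \ref{spikevol}. Each element of $Z$ has bounded displacement at the points $\g_uh_uy$, hence at the $x_k$ by convexity. So the norms $\|\cdot\|_{x_k}$ are bounded on $\R[Z]$ by a single norm. For $|u_i|\le r_i$, the elements $\g_u$ have bounded displacement at $x_k$, so $\|e^{u\cdot X}\|_{x_k}\lesssim1$. Hence $\|X_1\|_{x_k}\lesssim1/r_1$, and Lemma \ref{approx} applies to $\n=\R X_1$ and $Y_k=\{x_k\}$.

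Take $\eps>0$ such that $\|g-1\|_x<2\eps$ implies $\sigma_x(g)<\eta$. Choose $g_k\in\exp(\R X_1)$ with $\|g_k-1\|_{x_k}=\eps$. As $\theta(g_k)=0$, Lemma \ref{small} bounds $\delta_{x_k}(g_k)$ below by a positive constant. Write $g_k=\g_kh_k$ with $\g_k\in Z$ and $\|h_k-1\|_{x_k}\to0$. Then $\ell(\g_k)=\ell(h_k)\to0$, and $\g_k$ has the required properties for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
If $\overline M$ and the map exist, then $H_n(\G,\T)\simeq H_n(\overline M,\partial\overline M;\Q)\ne0$, and Theorem \ref{main} applies.

Conversely, suppose that $\mu(M)<\infty$. Consider the continuous invariant function
\[
\varphi(x)=\sum_{\g\ne1,\ \theta(\g)<\eta}\Bigl(\eta-\max\bigl(\delta_x(\g),2\ell(\g)\bigr)\Bigr)^+ .
\]
It is proper on $M$, because $\#S_{\eta/4}(x)\to\infty$. Call an element $\g$ of this sum \emph{active} at $x$ if $2\ell(\g)\le\delta_x(\g)\le\eta$. The other terms are constant near $x$. The active elements generate a nilpotent group, and they satisfy $\delta_x(\g)>\ell(\g)$ because the action is free.

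By Lemma \ref{aver}, there is $y\in C$ with $\delta_y(\g)<\delta_x(\g)$ for all $\g$ active at $x$. These $y$ form a convex cone, and a given $y$ also works for the points near $x$. A partition of unity gives a smooth equivariant choice $x\mapsto y$, homogeneous of degree one. It defines a vector field on $M$, which we rescale to be complete. By Fact \ref{conv}, $\delta_x(\g)$ decreases strictly along the flow wherever $\g$ is active. So $\varphi$ is non-decreasing along the flow. By Lemma \ref{strict}, it is strictly increasing in $\{\varphi\ge c\}$ for some $c$.

As $\varphi$ is proper, every flow line which meets $\{\varphi>c\}$ crosses the compact set $N=\{\varphi=c+1\}$ exactly once. In a flow box, $N$ is the graph of a continuous function. So $\{\varphi\le c+1\}$ is a compact manifold with boundary $N$, and $\{\varphi\ge c+1\}$ is homeomorphic to $N\times[0,\infty)$. This gives $\overline M$.

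For any $\overline M$, the open collars and the sets $M^\eta$ form two bases of neighbourhoods of infinity in $M$. Within each family, the inclusions lift to homotopy equivalences between the preimages in $\Om$; for the second family this is Proposition \ref{type}. By interleaving the two families, the preimage of a small collar includes into $\Om^\eta$ as a homotopy equivalence. As $\G$ acts freely on this preimage, its equivariant map to the poset $\mathcal P$ lifts up to homotopy to an equivariant map to $\T$.
\end{proof}

\subsection{Holonomy of the ends}

If $M$ is the interior of a compact manifold $\overline M$ and $N$ is a component of $\partial\overline M$, we write $\G_N$ for the image of $\pi_1(N)$ in $\G$.

\begin{prop}\label{ends}
Suppose that $M$ is the interior of a compact manifold.
\begin{enumerate}
\item If $\mu(M)<\infty$, then each $\G_N$ contains a cuspidal subgroup.
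\item If each $\G_N$ has infinite index in $\G$ and normalises a cuspidal subgroup, then $\mu(M)<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Theorem \ref{boundary}, $\G_N$ is the stabiliser of a component of $\T$. A cuspidal group fixes the vertex it defines.

(2) Choose $\eta$ such that $M^\eta$ lies in a union of disjoint open collars, and view $N$ as a cross-section of its collar $E$. The group $\G_N$ fixes a vertex of $\T$. By Proposition \ref{type}, the inclusion $N\to M$ is therefore homotopic to a map $f_N:N\to M^\eta$.

Lift $E$, $N$ and this homotopy to $M'=\Om/\G_N$. The lift of $f_N$ lands in a component $E'$ of the preimage of the collars. Since $N$ separates $M'$ into two non-compact parts, $[N]\ne0$ in $H_{n-1}(M';\Q)$. So $H_{n-1}(E';\Q)\ne0$, and $E'$ is a finite cover of a collar. As $M'\to M$ has infinite degree, there is a further component $E''\ne E,E'$. If $E'\ne E$, a proper line from the end of $E$ to infinity in $E''$ can be chosen to avoid $E'$ and to cross $N$ once. This is impossible, because $f_N$ is homologous to $N$. So $E'=E$, and $f_N$ is homologous to $N$ in $E$.

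Consequently the class $\sum_N[f_N]$ is non-zero in $H_{n-1}(M^\eta;\Q)$, and it vanishes in $H_{n-1}(M;\Q)$. Hence $H_n(M,M^\eta;\Q)\ne0$, and Theorem \ref{main} applies. (If $\partial\overline M$ is empty, there is nothing to prove.)
\end{proof}

\begin{coro}\label{low}
Let $n\in\{2,3\}$, and suppose that $\G$ is not virtually abelian. Then $M$ has finite volume if and only if it is the interior of a compact manifold, each boundary component $N$ is an $(n-1)$-torus, and each $\G_N$ is cuspidal.
\end{coro}

\begin{proof}
By Theorem \ref{boundary} and Proposition \ref{ends}, it only remains to show that $N$ is a torus when $n=3$ and $\mu(M)<\infty$. The closed orientable surface $N$ is homotopy equivalent to $E\G\times_{\G_N}\T_0$, for a component $\T_0$ of $\T$. So $\pi_1(N)$ acts on the universal cover of $\T_0$, and the stabiliser of a vertex $v$ lying over $P$ maps isomorphically onto the normaliser of $P$. It thus contains a canonical copy $P_v$ of $P$, and the groups attached to adjacent vertices are nested.

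If some $P_v$ is not cyclic, then $\pi_1(N)$ contains a non-cyclic nilpotent group. Otherwise all the $P_v$ are commensurable, so $\pi_1(N)$ commensurates an infinite cyclic subgroup. In both cases $N$ is a torus.
\end{proof}

\subsection{Invariance under type-preserving isomorphisms}

\begin{coro}
Let $\Om_1/\G_1$ and $\Om_2/\G_2$ be as above, of dimensions $n_1$ and $n_2$, and suppose that $\Om_1/\G_1$ has finite volume. Suppose that an isomorphism $\G_1\to\G_2$ induces a bijection between the cuspidal subgroups. Then $n_2\ge n_1$, with equality if and only if $\Om_2/\G_2$ has finite volume.
\end{coro}

\begin{proof}
By Proposition \ref{type} and Theorem \ref{main}, $H_k(\G,\T)$ vanishes for $k>n$, and it is non-zero for $k=n$ exactly when the volume is finite. These homology groups are the same for $\G_1$ and $\G_2$.
\end{proof}

\end{document}
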